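\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide, enumerate}
\usepackage[utf8]{inputenc}

\title[Hyperbolicity versus homoclinic tangencies]{Hyperbolicity versus homoclinic tangencies for iterates of polynomial automorphisms of $\mathbb{C}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\cd}{{\mathbb{C}^2}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\fr}{\partial}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\length}{length}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}

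\begin{document}

\begin{abstract}
Let $f$ be a composition of Hénon mappings of $\cd$. We prove that the Palis dichotomy holds for the iterates of $f$: either $f$ is uniformly hyperbolic, or there are vectors $\tau_n\to0$ such that $f^n+\tau_n$ has a generic homoclinic tangency for every large $n$. There is no restriction on the Jacobian. The proof rests on a new criterion: $f$ is hyperbolic if and only if the stable and unstable manifolds of a single saddle point remain transverse when one of them is slightly translated.

We also show that among compositions of $N$ Hénon mappings with bounded coefficients, every non-hyperbolic map lies within $O(1/N)$ of the bifurcation locus. The Palis conjecture in a fixed degree remains open.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a finite composition of \emph{Hénon mappings}
$$h(x,y)=(P(x)-by,\,x),\qquad P \text{ monic},\quad \deg P\geq2,\quad b\neq0.$$
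Up to conjugacy, these are all the polynomial automorphisms of $\cd$ with positive entropy \cite{fm}. One says that $f$ is \emph{hyperbolic} if its Julia set is a uniformly hyperbolic set. In this setting, a conjecture of Palis predicts that every map can be approximated either by hyperbolic maps or by maps with a homoclinic tangency. For real surface diffeomorphisms in the $C^1$ topology this is a theorem of Pujals and Sambarino \cite{ps}. Their proof uses localized perturbations, which do not exist in the holomorphic category.

The known complex results replace hyperbolicity by a form of stability. Call a family \emph{weakly stable} if its periodic points do not change type. Dujardin and Lyubich \cite{dl} proved that when $\abs{\jac f}<(\deg f)^{-2}$, the map $f$ is either weakly stable or a limit of maps with tangencies. Berger and Dujardin \cite{bd} moved the first alternative closer to hyperbolicity. For dissipative families, among others, they showed that weak stability yields a conjugacy almost everywhere for all hyperbolic invariant measures, and that a weakly stable family containing one hyperbolic map consists of hyperbolic maps. Later work has given sufficient conditions for hyperbolicity \cite{saddle, bedu, lp} and restrictions on stable families \cite{degenerate, cdu}. As far as we know, none of these results creates a bifurcation from the mere failure of hyperbolicity. The obstacle is the possible existence of open sets of stable non-hyperbolic maps, as in the Fatou conjecture in dimension 1.

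\medskip

In this paper we obtain the dichotomy with hyperbolicity itself as the first alternative. The price is that $f$ must be replaced by its iterates. In exchange, the perturbations are translations. For $\tau\in\cd$, write $f^n+\tau$ for the automorphism $z\mapsto f^n(z)+\tau$.

\begin{theo}\label{theo:palis}
Let $f$ be a composition of Hénon mappings. Exactly one of the following holds.
\begin{enumerate}[(i)]
\item $f$ is hyperbolic. In this case there exists $\e>0$ such that $f^n+\tau$ is hyperbolic for all $n\geq1$ and $\norm\tau<\e$.
\item There is a sequence $\tau_n\to0$ such that, for every large $n$, the map $f^n+\tau_n$ has a generic homoclinic tangency.
\end{enumerate}
\end{theo}

Here ``generic'' means that the tangency is quadratic and unfolds with non-zero speed as $\tau$ varies. The map $f^n+\tau$ has the same degree and the same differential as $f^n$, and it is uniformly close to $f^n$ on the whole of $\cd$. In particular the theorem applies within the class of area-preserving maps.

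One may identify a composition with the periodic sequence of its factors, so that $f$ and $f^n$ become the same object. Then $f^n+\tau$ is conjugate to a sequence that differs from that of $f$ by $O(\norm\tau)$. So Theorem \ref{theo:palis} is the Palis conjecture in the space of periodic sequences of Hénon mappings, endowed with the uniform distance.

\medskip

The main step is the following characterization of hyperbolicity. We denote by $J^*$ the closure of the set of saddle periodic points, which we call \emph{saddles}.

\begin{theo}\label{theo:criterion}
Let $p$ and $q$ be saddles of $f$, possibly equal. The following are equivalent:
\begin{enumerate}[(a)]
\item $f$ is hyperbolic;
\item for every small enough $\tau\in\cd$, all intersections of $W^u(p)+\tau$ with $W^s(q)$ are transverse;
\item every point of $J^*$ has a neighborhood in which no tangent line to $W^u(p)$ is parallel to a tangent line to $W^s(q)$.
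\end{enumerate}
\end{theo}

A rational map is hyperbolic if and only if its postcritical set stays away from its Julia set, and condition (c) plays the same role for a map without critical points. The geometric criteria of Bedford and Smillie \cite{bs8}, of \cite{bd} and of Bedford and Dujardin \cite{bedu} assume that the invariant manifolds have uniform geometry. Our task is to \emph{prove} this uniformity. Condition (c) bounds the slope of $W^u(p)$ near $J^*$. It could still fail to be a union of graphs there, because its parameterization may have asymptotic values, and we show that this does not happen. The argument uses the Denjoy--Carleman--Ahlfors Theorem, which was brought into polynomial dynamics by Eremenko and Levin \cite{el}, and into the present subject in \cite{dl}. We use it in a way that requires no dissipation.

\medskip

Our last theorem is quantitative, and it applies to all long compositions, not only to iterates. Let $F=h_N\circ\cdots\circ h_1$, with $h_j(x,y)=(P_j(x)-b_jy,x)$. For $t\in\cc^N$, let $F_t$ be the map obtained by replacing each $P_j$ by $P_j+t_j$.

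\begin{theo}\label{theo:long}
Assume that the $b_j$ and the coefficients of the $P_j$ have modulus at most $M$, where $M\geq1$, and that $N\geq240M^2$. If the family $(F_t)$ is weakly stable in the polydisk
\begin{equation}\label{eq:polydisk}
\max_j\abs{t_j}<\frac{240M^2}{N},
\end{equation}
then $F$ is hyperbolic.
\end{theo}

Thus non-hyperbolic stability components, if they exist, have thickness $O(1/N)$, whatever the degrees of the factors. The idea that stability under time-dependent perturbations forces hyperbolicity is due to Franks \cite{franks}, for diffeomorphisms of compact manifolds. Here the period $N$ is fixed, and only periodic orbits are assumed to persist.

Combined with \cite{dl}, these theorems have the following consequence.

\begin{coro}\label{coro:sinks}
Let $f$ and $F$ be as above, dissipative and not hyperbolic.
\begin{itemize}
\item There is a sequence $\tau_n\to0$ such that $f^n+\tau_n$ has infinitely many sinks for every large $n$.
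\item The polydisk \eqref{eq:polydisk} contains a parameter for which $F_t$ has infinitely many sinks. If $\abs{\jac F}<(\deg F)^{-2}$, it also contains a parameter with a homoclinic tangency.
\end{itemize}
\end{coro}

We do not prove the Palis conjecture in a fixed degree. In Theorem \ref{theo:palis} the iterate may have to grow as the perturbation shrinks, and Theorem \ref{theo:long} shows that non-hyperbolic components are thin, not that they are empty. Nor do we decide whether weak stability always implies structural stability on $J^*$, a question left open in \cite{bd}. Under a summability condition we do show that all large iterates of $f$ lie exactly on the bifurcation locus (Proposition \ref{prop:summable}).

\medskip

The paper is arranged as follows. Background and a few facts on entire curves are gathered in \S\ref{sec:prel}. The implication (c)$\Rightarrow$(a) of Theorem \ref{theo:criterion} is proved in \S\ref{sec:directions}. In \S\ref{sec:tangencies} we turn tangencies of translated manifolds into homoclinic tangencies, and complete the proofs of Theorems \ref{theo:palis} and \ref{theo:criterion}. Theorem \ref{theo:long} and Corollary \ref{coro:sinks} are proved in \S\ref{sec:long}. We write $\dd_r$ for the disk $D(0,r)\subset\cc$, and $\dd=\dd_1$.

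\section{Preliminaries}\label{sec:prel}

\subsection{Compositions of Hénon mappings}\label{subs:henon}
Let $f$ be such a composition, of degree $d$. As usual, $K^\pm$ is the set of points with bounded orbit under $f^{\pm1}$, and $J=\fr K^+\cap\fr K^-\supset J^*$ is the Julia set. If $p$ is a saddle of period $\ell$, then $W^{s/u}(p)$ denotes the stable or unstable manifold of the fixed point $p$ of $f^\ell$, and $E^{s/u}(p)$ is its tangent line at $p$. We use the following facts from \cite{bs1} and \cite[\S9]{bls}.
\begin{itemize}
\item The limits $G^\pm=\lim d^{-n}\log^+\norm{f^{\pm n}}$ are locally uniform and vanish exactly on $K^\pm$. They satisfy $G^\pm\circ f^{\pm1}=d\,G^\pm$ and $\max(G^+,G^-)=\log^+\norm z+O(1)$.
\item Each of $K^+$ and $K^-$ accumulates at a single point of the line at infinity, and these two points differ. So $K^-\cap(K^+-\tau)$ is bounded for every $\tau$.
\item For any two saddles $p$ and $q$, the curves $W^u(p)$ and $W^s(q)$ have a transverse intersection, and their intersections lie in $J$.
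\item If $f$ is hyperbolic, every interior point of $K^+$ (resp. $K^-$) is in the basin of a sink (resp. a source).
\end{itemize}

Following \cite{bd}, a curve $W$ has \emph{size $r$ at $p$} if some neighborhood of $p$ in $W$ is a graph of slope at most 1 over the disk of radius $r$ about $p$ in $T_pW$. The first assertion below is from \cite{saddle}. The second goes back to \cite{bs8}; see \cite[Prop. 5.2]{bd}, and \cite[\S2]{bedu} for a self-contained proof.

\begin{thm}\label{thm:known}
The map $f$ is hyperbolic in each of the following cases:
\begin{enumerate}
\item $J^*$ is a hyperbolic set;
\item there exists $r>0$ such that, for every saddle $p$, the curves $W^s(p)$ and $W^u(p)$ have size $r$ at $p$ and make an angle at least $r$ at $p$.
\end{enumerate}
\end{thm}

With the notation of Theorem \ref{theo:long}, extend $P_k$, $b_k$ and $t_k$ to $k\in\zz$ with period $N$. The orbit of the point $(x_1,x_0)$ under $F_t$ is described by the recurrence
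\begin{equation}\label{eq:recurrence}
x_{k+1}-P_k(x_k)+b_kx_{k-1}=t_k .
\end{equation}

\begin{lem}\label{lem:bounded}
If the $b_k$ and the coefficients of the $P_k$ are bounded by $M\geq1$, and $\abs{t_k}\leq1$, then every periodic solution of \eqref{eq:recurrence} is bounded by $2M+3$.
\end{lem}

\begin{proof}
Let $X=\abs{x_k}$ be the maximal modulus. If $X\geq2M+1$, then $X^2/2\leq\abs{P_k(x_k)}\leq(1+M)X+1$, so $X\leq2M+3$.
\end{proof}

If $\tau=(\tau',\tau'')$, the translation by $(0,\tau'')$ conjugates $f^n+\tau$ to a composition with the same factors as $f^n$, except that the constant terms of the first and last factors are changed by $O(\norm\tau)$. So all of the above applies to $f^n+\tau$, and its periodic orbits are bounded uniformly in $n$ for small $\tau$.

The \emph{bifurcation locus} of a holomorphic family is the set of parameters that have no weakly stable neighborhood. In a weakly stable family over a ball or a polydisk, every saddle has a global holomorphic continuation. Indeed the periodic points of a given period form an analytic set that is proper over the parameter space, and this set is locally a graph at every saddle. The following results are Proposition 4.14, Corollary 4.5 and the main theorem of \cite{dl}.

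\begin{thm}\label{thm:dl}
Consider a holomorphic family of dissipative maps of constant degree $d$. A parameter with a non-persistent homoclinic tangency belongs to the bifurcation locus. Parameters with infinitely many sinks are dense in the bifurcation locus. If $\abs{\jac}<d^{-2}$ throughout the family, so are parameters with a homoclinic tangency.
\end{thm}

\subsection{Invariant manifolds as entire curves}
Let $p$ be a saddle of period $\ell$ with unstable multiplier $u$. There is an injective holomorphic immersion $\psi=\psi^u:\cc\to\cd$, with image $W^u(p)$, such that $\psi(0)=p$ and $f^\ell(\psi(\zeta))=\psi(u\zeta)$. Since $G^-\circ\psi=0$ and $G^+(\psi(u\zeta))=d^\ell G^+(\psi(\zeta))$, the coordinates of $\psi$ are entire functions of finite order. Everything we say about unstable manifolds has a stable counterpart.

\begin{lem}\label{lem:lines}
There is no line $L$ and no $m\geq1$ such that $f^{km}(L)$ is a line for every $k\in\zz$. In particular the Gauss map $[\psi']:\cc\to\pp^1$ is not constant.
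\end{lem}

\begin{proof}
Otherwise each $f^{km}|_L$ is an affine function of an affine coordinate $t$ on $L$. So for $R\geq1$,
$$\max_{\abs t\leq R}\norm{f^{km}}\leq R\max_{\abs t\leq1}\norm{f^{km}}.$$
Letting $k\to\pm\infty$, we see that $G^+$ and $G^-$ are both bounded on $L$, which is impossible. If $[\psi']$ were constant, $W^u(p)$ would be contained in a line invariant under $f^\ell$.
\end{proof}

An \emph{asymptotic point} of $\psi$ is a point of $\cd$ that is the limit of $\psi$ along a path tending to infinity in $\cc$. The next lemma says that such a point is approached at most polynomially fast.

\begin{lem}\label{lem:asymptotic}
The map $\psi$ has finitely many asymptotic points. If $z_*$ is one of them, there exist $c,\kappa>0$ such that
$$\norm{\psi(\zeta)-z_*}\geq c\abs\zeta^{-\kappa}\quad\text{for }\abs\zeta\geq1.$$
\end{lem}

\begin{proof}
By the Denjoy--Carleman--Ahlfors Theorem \cite{nevanlinna}, an entire function of finite order has finitely many asymptotic values. Applying this to both coordinates gives the first assertion.

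The finite set of asymptotic points is invariant under $f^\ell$. So $z_*$ is fixed by some iterate $g$ of $f^\ell$. Write $g(\psi(\zeta))=\psi(v\zeta)$, with $\abs v>1$. The only fixed point of $g$ on $W^u(p)$ is $\psi(0)$, hence
$$c:=\min_{1\leq\abs\zeta\leq\abs v}\norm{\psi(\zeta)-z_*}>0.$$
Let $C>1$ be a Lipschitz constant for $g^{-1}$ on $B(z_*,c)$. If $\abs v^k\leq\abs\zeta\leq\abs v^{k+1}$, then $\norm{\psi(\zeta)-z_*}\geq cC^{-k}$, since otherwise $\psi(v^{-k}\zeta)=g^{-k}(\psi(\zeta))$ would lie in $B(z_*,c)$. So we may take $\kappa=\log C/\log\abs v$.
\end{proof}

\begin{lem}\label{lem:rado}
For any saddles $p,q$ and any $\tau\in\cd$, the curves $W^u(p)+\tau$ and $W^s(q)$ have no open piece in common.
\end{lem}

\begin{proof}
Let $\psi^u$ and $\psi^s$ parameterize $W^u(p)$ and $W^s(q)$. Suppose that the analytic set $\{(\zeta,\eta),\ \psi^u(\zeta)+\tau=\psi^s(\eta)\}$ has a component of dimension 1. Since $\psi^u$ and $\psi^s$ are injective immersions, this component is the graph of a holomorphic function $\eta$ over a domain $\Omega\subset\cc$. The graph is closed, so $\eta$ tends to infinity at every point of $\fr\Omega$. By Radó's Theorem, $1/\eta$, extended by 0, is holomorphic near $\fr\Omega$. Hence $\Omega$ is dense in $\cc$. It follows that $\psi^u(\cc)$ is contained in the bounded set $K^-\cap(K^+-\tau)$, which contradicts Liouville's Theorem.
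\end{proof}

\section{Tangent directions and hyperbolicity}\label{sec:directions}

\subsection{Sets of directions}
For an open set $B\subset\cd$ and a saddle $p$, define
$$\Theta^u(B)=\{T_zW^u(p),\ z\in W^u(p)\cap B\}\subset\pp^1,$$
and define $\Theta^s(B)$ in the same way. For two saddles $p$ and $q$, let $\mathcal T$ be the closure of the set of $\tau\in\cd$ such that $W^u(p)+\tau$ has a tangency with $W^s(q)$.

\begin{lem}\label{lem:theta}
The sets $\Theta^{s/u}(B)$ are open. Neither they nor $\mathcal T$ depend on the choice of the saddles.
\end{lem}

\begin{proof}
Openness follows from Lemma \ref{lem:lines} and the open mapping theorem.

Let $p'$ be another saddle, with unstable parameterization $\psi$, and suppose that $\psi(\zeta_0)\in B$. The curve $W^u(p)$ meets $W^s(p')$ transversally and is invariant under an iterate of $f$. By the inclination lemma, near $\zeta_0$ the map $\psi$ is a uniform limit of parameterizations $\phi_k$ of disks in $W^u(p)$. Since $[\psi']$ is not constant, the Hurwitz Theorem shows that for large $k$, the map $[\phi_k']$ takes the value $[\psi'(\zeta_0)]$ at a point close to $\zeta_0$. So the set $\Theta^u(B)$ defined by $p'$ is contained in the one defined by $p$, and by symmetry they are equal.

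Finally, $\tau\in\mathcal T$ if and only if, for every $\delta>0$, there is a ball $B$ of radius $\delta$ such that $\Theta^u(B)\cap\Theta^s(B+\tau)\neq\emptyset$. This condition does not involve the saddles.
\end{proof}

In this notation, condition (b) of Theorem \ref{theo:criterion} says that $0\notin\mathcal T$. Condition (c) says that every point of $J^*$ has a neighborhood $B$ with $\Theta^u(B)\cap\Theta^s(B)=\emptyset$. Taking balls of small radius, we see that (b) implies (c).

\subsection{Unstable manifolds of bounded slope}
Here is the key statement. Note that the size of the graph does not depend on $p$.

\begin{prop}\label{prop:graph}
Let $p$ be a saddle, let $B=B(a,\rho)$ be a ball, and let $(x,y)$ be orthonormal affine coordinates. Assume that $\abs{dy}\leq A\abs{dx}$ along $W^u(p)\cap B$. Then every point $(x_0,y_0)$ of $W^u(p)\cap B(a,\rho/2)$ has a neighborhood in $W^u(p)$ which is contained in $B$ and is a graph over the disk $D\big(x_0,\rho/(2+2A)\big)$.
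\end{prop}

\begin{proof}
Write $\psi=(\psi_1,\psi_2)$ in these coordinates, and put $\Omega=\psi^{-1}(B)$ and $A'=1+A$. On $\Omega$ we have $\norm{\psi'}\leq A'\abs{\psi_1'}$. In particular $\psi_1$ is a local biholomorphism on $\Omega$.

\medskip\noindent{\bf Step 1.} Lifting paths.

\smallskip
Let $\zeta_0\in\Omega$, and let $\gamma$ be a piecewise smooth path in $\cc$, starting at $\psi_1(\zeta_0)$, with
$$A'\length(\gamma)<\dist(\psi(\zeta_0),\fr B).$$
Consider the maximal lift $\tilde\gamma$ of $\gamma$ under $\psi_1|_\Omega$ that starts at $\zeta_0$. The path $\psi\circ\tilde\gamma$ has length at most $A'\length(\gamma)$, so it converges to a point $z_*\in B$, whose first coordinate lies on $\gamma$. If $\tilde\gamma$ has a finite cluster point at its end, this point is in $\Omega$ and the lift extends through it. So either the whole of $\gamma$ lifts, or $\tilde\gamma$ tends to infinity and $z_*$ is an asymptotic point. In the second case we say that $\gamma$ is \emph{blocked at $z_*$}.

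It is enough to prove that no straight segment is blocked. Indeed, lifting the radii of $D(x_0,\rho/(2A'))$ then gives a holomorphic branch of $\psi_1^{-1}$ on this disk, hence the desired graph.

\medskip\noindent{\bf Step 2.} A blocked segment gives a map defined on a half-plane.

\smallskip
Suppose that a segment is blocked at $z_*$. Translating the coordinates and rotating $x$, we may assume that $z_*=0$ and that the segment approaches 0 along the positive real axis. We then have a path $\sigma:(-\infty,t_0]\to\Omega$ such that
\begin{equation}\label{eq:ray}
\psi_1(\sigma(t))=e^t,\qquad \norm{\psi(\sigma(t))}\leq A'e^t,\qquad \lim_{t\to-\infty}\sigma(t)=\infty .
\end{equation}
By Lemma \ref{lem:asymptotic}, we can choose a ball $B(0,\delta)\subset B$ that contains no asymptotic point other than 0. Decrease $t_0$ so that $2A'e^{t_0}<\delta$.

For large $T$, let
$$Q_T=\{w\in\cc,\ -T<\operatorname{Re}w<t_0,\ \abs{\operatorname{Im}w}<T\}.$$
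Join $-T$ to a point $w\in Q_T$ by a vertical segment followed by a horizontal one, and let $\gamma_w$ be the image of this path under the exponential map. Then $\gamma_w$ avoids 0 and has length at most $Te^{-T}+e^{t_0}$. Apply Step 1 with $\zeta_0=\sigma(-T)$. For large $T$, the image of the lift under $\psi$ stays within distance
$$A'\big(e^{-T}+Te^{-T}+e^{t_0}\big)\leq2A'e^{t_0}<\delta$$
of the origin. So $\gamma_w$ could only be blocked at 0, and this is excluded because $\gamma_w$ avoids 0.

The endpoints of these lifts depend continuously on $w$. They define a holomorphic function on $Q_T$, which agrees with $\sigma$ on the real axis. Letting $T\to\infty$, we extend $\sigma$ to a holomorphic map
$$\sigma:\{\operatorname{Re}w<t_0\}\longrightarrow\Omega,\qquad \psi_1\circ\sigma=\exp .$$

\medskip\noindent{\bf Step 3.} Conclusion.

\smallskip
Assume first that $\sigma$ is not injective. If $\sigma(w_1)=\sigma(w_2)$, then $w_1-w_2\in2\pi i\zz$, and since $\psi_1$ is locally injective on $\Omega$, the number $w_1-w_2$ is a period of $\sigma$. So for some $k\geq1$ we have $\sigma(w)=\tilde\sigma(e^{w/k})$, where $\tilde\sigma$ is injective on a punctured disk. By \eqref{eq:ray}, $\tilde\sigma$ is unbounded near 0, so it has a pole there. Thus $\Omega$ contains a neighborhood of infinity, and $\psi$ is bounded, which is absurd.

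Therefore $\sigma$ is univalent on a half-plane. The Koebe growth theorem gives $\abs{\sigma(-t)}=O(t^2)$ as $t\to+\infty$. By \eqref{eq:ray} and Lemma \ref{lem:asymptotic}, for large $t$ and some $c'>0$,
$$A'e^{-t}\geq\norm{\psi(\sigma(-t))}\geq c\abs{\sigma(-t)}^{-\kappa}\geq c'\,t^{-2\kappa}.$$
This is again absurd, so no segment is blocked.
\end{proof}

\subsection{The hyperbolicity criterion}

\begin{thm}\label{thm:ca}
If every point of $J^*$ has a neighborhood $B$ such that $\Theta^u(B)\cap\Theta^s(B)=\emptyset$, then $f$ is hyperbolic.
\end{thm}

\begin{proof}
We check the two hypotheses of Theorem \ref{thm:known} (2).

Let $a\in J^*$, and let $B=B(a,\rho)$ be a ball as in the statement. Since $B$ contains a saddle, the open set $\Theta^s(B)$ is not empty. Choose orthonormal coordinates in which the vertical direction belongs to it. Then $\Theta^u(B)$ avoids a neighborhood of the vertical direction. By Lemma \ref{lem:theta}, there is a single constant $A$ such that $\abs{dy}\leq A\abs{dx}$ in $B$ along the unstable manifolds of \emph{all} saddles. By Proposition \ref{prop:graph} and the Cauchy estimates, there is $r>0$ such that $W^u(p)$ has size $r$ at $p$ for every saddle $p\in B(a,\rho/2)$. The same argument applies to stable manifolds. Since $J^*$ is compact, one value of $r$ works for all saddles.

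Suppose now that the angle between $E^u(p_n)$ and $E^s(p_n)$ tends to 0 along a sequence of saddles. After extraction, $p_n$ converges to some $a\in J^*$, and unstable disks of uniform size through the $p_n$ converge to a disk $D$ through $a$. Both $E^u(p_n)$ and $E^s(p_n)$ tend to $T_aD$.

Fix $k\in\zz$, and let $B$ be a neighborhood of $f^k(a)$ as in the statement. Let $\theta$ be the tangent direction to $f^k(D)$ at $f^k(a)$. The disk $f^k(D)$ is a limit of unstable disks. If its Gauss map is not constant, the Hurwitz Theorem gives $\theta\in\Theta^u(B)$. But $\Theta^u(B)$ is open, and $\theta$ is the limit of the directions $E^s(f^k(p_n))\in\Theta^s(B)$. This contradicts the choice of $B$.

Hence $f^k(D)$ is contained in a line for every $k\in\zz$. All iterates of the line containing $D$ are then lines, contrary to Lemma \ref{lem:lines}. So the angles are bounded from below, and the proof is complete.
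\end{proof}

\section{Creation of homoclinic tangencies}\label{sec:tangencies}

\subsection{Closing up invariant manifolds}
The following is a version of the Birkhoff--Smale construction, written in Shilnikov's cross coordinates. We give the proof because we need to control large pieces of the invariant manifolds.

\begin{prop}\label{prop:closing}
Let $\phi$ be an automorphism of $\cd$ with a saddle fixed point $p$, whose invariant manifolds are parameterized by $\psi^u$ and $\psi^s$. Let $(g_\tau)$ be a holomorphic family of automorphisms such that $g_{\tau_0}(W^u(p))$ has a transverse intersection with $W^s(p)$. Fix $R>0$.

Then there is a neighborhood $U$ of $\tau_0$ with the following property. For $\tau\in U$ and large $m$, the map $g_\tau\circ\phi^m$ has a saddle fixed point $p_{m,\tau}$, and there are parameterized disks
$$\psi^u_{m,\tau}:\dd_R\to W^u(p_{m,\tau}),\qquad \psi^s_{m,\tau}:\dd_R\to W^s(p_{m,\tau}),$$
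holomorphic in $(\tau,\zeta)$, which converge uniformly on $U\times\dd_R$ to $g_\tau\circ\psi^u$ and $\psi^s$ respectively.
\end{prop}

\begin{proof}
We work in the chart $(x,y)\mapsto\psi^u(\delta x)+\psi^s(\delta y)-p$ on $\dd^2$, with $\delta$ small. The axes are the local invariant manifolds, and $\phi$ is $C^1$ close to its linear part. By the graph transform, there are holomorphic functions $\alpha_m$ and $\beta_m$ on $\dd^2$, tending uniformly to 0, such that
$$\phi^m\big(\alpha_m(\xi,\eta),\eta\big)=\big(\xi,\beta_m(\xi,\eta)\big).$$

Conjugating by $\phi^k$ replaces $g_\tau\circ\phi^m$ by $(\phi^k\circ g_\tau\circ\phi^k)\circ\phi^{m-2k}$. Taking $k$ large, we may therefore assume that the transverse intersection is of the form $g_{\tau_0}(a,0)=(0,b)$, with $a,b\in\dd_{1/2}$. For the same reason, it is enough to approximate the disk $\{0\}\times\dd_{1/2}$ and the image under $g_\tau$ of $\dd_{1/2}\times\{0\}$.

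By transversality and the implicit function theorem, there is a map $\Phi_\tau=(\Phi_\tau^1,\Phi_\tau^2)$, holomorphic in $(\tau,x',y)$ near $(\tau_0,0,0)$ and with values in $\dd_{1/2}^2$, such that
$$g_\tau\big(\Phi^1_\tau(x',y),y\big)=\big(x',\Phi^2_\tau(x',y)\big).$$
Put $z_i=(\alpha_m(\xi_i,\eta_i),\eta_i)$. Then $g_\tau\circ\phi^m(z_i)=z_{i+1}$ as soon as
\begin{equation}\label{eq:cross}
(\xi_i,\eta_{i+1})=\Phi_\tau\big(\alpha_m(\xi_{i+1},\eta_{i+1}),\,\beta_m(\xi_i,\eta_i)\big).
\end{equation}
For large $m$, the Cauchy estimates show that the right hand side is a $\frac12$-Lipschitz map from $\overline\dd{}^{\,4}_{3/4}$ to $\dd_{1/2}^2$, for the sup norms. We apply the contraction principle three times, in spaces of bounded sequences. In each case the solution is holomorphic in the data and in $\tau$.

First, the system of equations \eqref{eq:cross} for $i\in\zz$ has a unique solution. By shift invariance it is a constant $(\xi_*,\eta_*)$, and it gives a fixed point $p_{m,\tau}$.

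Next, given $\eta_0\in\dd_{3/4}$, the equations with $i\geq0$ have a unique solution. Let $e_i$ be the distance from $(\xi_i,\eta_{i+1})$ to $(\xi_*,\eta_*)$. For $i\geq1$ we have $e_i\leq\frac12\max(e_{i-1},e_i,e_{i+1})$, so $\sup_{j\geq i}e_j=O(2^{-i})$. As $\eta_0$ varies, $z_0$ describes a graph over the $y$-axis. This graph contains $p_{m,\tau}$ and tends to the axis as $m\to\infty$. Its forward iterates under $g_\tau\circ\phi^m$ converge to $p_{m,\tau}$, uniformly and exponentially fast.

Finally, given $\xi_0\in\dd_{3/4}$, we solve the equations with $i\leq-1$. The point $\phi^m(z_0)=(\xi_0,\beta_m(\xi_0,\eta_0))$ describes a graph that tends to the $x$-axis. The image of this graph under $g_\tau$ contains $p_{m,\tau}$, and its backward iterates converge to $p_{m,\tau}$ in the same way.

By the Cauchy estimates, the tangent vectors at $p_{m,\tau}$ to these two disks are exponentially contracted, in forward and in backward time respectively. So $p_{m,\tau}$ is a saddle, and the disks lie in its stable and unstable manifolds.
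\end{proof}

\begin{lem}\label{lem:quadratic}
If $W^u(p)+\tau$ is tangent to $W^s(q)$, then there is $\tau_0$ arbitrarily close to $\tau$ such that $W^u(p)+\tau_0$ has a quadratic tangency with $W^s(q)$.
\end{lem}

\begin{proof}
Both Gauss maps are non-constant. So, after moving the two points of contact slightly, we may assume that the tangent lines there are still parallel and that neither point is an inflection point. In suitable affine coordinates, the two curves are then locally graphs of functions $\varphi^u$ and $\varphi^s$ whose second derivatives do not vanish.

The equation $(\varphi^s)'(\hat x)=(\varphi^u)'(x)$ defines a holomorphic function $\hat x(x)$. For each $x$, the translation by
$$\tau(x)=\big(\hat x-x,\ \varphi^s(\hat x)-\varphi^u(x)\big)$$
makes the curves tangent. Its derivative is
$$\tau'(x)=\left(\frac{(\varphi^u)''(x)}{(\varphi^s)''(\hat x)}-1\right)\big(1,(\varphi^u)'(x)\big).$$
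So the tangency is quadratic whenever $\tau'(x)\neq0$. By Lemma \ref{lem:rado}, the function $\tau(x)$ is not constant, and the result follows.
\end{proof}

\begin{prop}\label{prop:tangency}
If $0\in\mathcal T$, then alternative (ii) of Theorem \ref{theo:palis} holds.
\end{prop}

\begin{proof}
Fix a saddle $p$, of period $\ell$, and an integer $0\leq j<\ell$. Let $\e>0$ be so small that $W^u(f^j(p))+\tau$ has a transverse intersection with $W^s(p)$ whenever $\norm\tau<\e$. By Lemmas \ref{lem:theta} and \ref{lem:quadratic}, there is $\tau_0$ with $\norm{\tau_0}<\e$ for which these two curves also have a quadratic tangency.

Apply Proposition \ref{prop:closing} with $\phi=f^\ell$ and $g_\tau=f^j+\tau$, so that $g_\tau\circ\phi^m=f^{j+\ell m}+\tau$. Take $R$ large enough for the two limit disks to contain the point of tangency. Choose affine coordinates in which the common tangent line is horizontal, and let $\tau=\tau_0+(0,s)$. Near the tangency, the unstable and stable disks of $p_{m,\tau}$ are graphs over the $x$-axis. Their difference $\Delta_m(s,x)$ converges uniformly to
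$$\Delta(s,x)=s+\Delta_0(x),\qquad\text{where }\Delta_0(x_0)=\Delta_0'(x_0)=0\ \text{ and }\ \Delta_0''(x_0)\neq0.$$
The map $(\Delta,\fr_x\Delta)$ has a non-degenerate zero at $(0,x_0)$. So for large $m$, the map $(\Delta_m,\fr_x\Delta_m)$ has a zero close to $(0,x_0)$, at which $\fr_x^2\Delta_m\neq0$ and $\fr_s\Delta_m\neq0$. This is a generic homoclinic tangency of $f^{j+\ell m}+\tau$, with $\norm\tau<\e$.

There are finitely many values of $j$, and $\e$ is arbitrarily small. This gives the sequence $(\tau_n)$.
\end{proof}

\subsection{Proofs of Theorems \ref{theo:palis} and \ref{theo:criterion}}
It remains to treat the hyperbolic case, which is standard.

\begin{prop}\label{prop:open}
If $f$ is hyperbolic, there exists $\e>0$ such that $f^n+\tau$ is hyperbolic for all $n\geq1$ and $\norm\tau<\e$.
\end{prop}

\begin{proof}
Insert the intermediate iterates of $f$ into a saddle cycle of $f^n+\tau$. This gives a periodic $\norm\tau$-pseudo-orbit of $f$, along which the product of the differentials is of saddle type. By Lemma \ref{lem:bounded}, for small $\tau$ all these pseudo-orbits lie in a fixed compact set.

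We claim that, uniformly in $n$, they lie in an arbitrarily small neighborhood of $J$ when $\tau$ is small. Otherwise, as $\tau\to0$, they accumulate at a point $w\notin J$. The orbit of $w$ is bounded, so $w$ is interior to $K^+$ or to $K^-$. Hence it is in the basin of a sink or of a source. Suppose it is a sink; the other case is symmetric. Then some of our pseudo-orbits enter a small neighborhood of the attracting cycle, where $Df$ contracts an adapted metric, and never leave it. Since they are periodic, they cannot be of saddle type. This proves the claim.

The stable and unstable cone fields of $f$ on $J$ extend to a neighborhood of $J$, and they remain invariant and expanded along $\norm\tau$-pseudo-orbits for small $\tau$. So the closure of the set of saddles of $f^n+\tau$ is a hyperbolic set. We conclude by Theorem \ref{thm:known} (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:criterion}]
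We have seen that (b) implies (c), and Theorem \ref{thm:ca} shows that (c) implies (a). If (b) fails, then $0\in\mathcal T$. By Proposition \ref{prop:tangency}, some maps $f^n+\tau$ with arbitrarily small $\tau$ have a homoclinic tangency, so they are not hyperbolic. By Proposition \ref{prop:open}, (a) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:palis}]
If $f$ is hyperbolic, Proposition \ref{prop:open} gives (i) and excludes (ii). If it is not, then $0\in\mathcal T$ by Theorem \ref{theo:criterion}, and Proposition \ref{prop:tangency} gives (ii).
\end{proof}

\section{Long compositions}\label{sec:long}

\subsection{Proof of Theorem \ref{theo:long}}
As in Mather's characterization of Anosov diffeomorphisms \cite{mather}, we obtain hyperbolicity by inverting the linearized equation on bounded sequences. Put
$$\e=\frac{240M^2}{N}\leq1\quad\text{and}\quad R=2M+3\leq5M.$$
Fix a saddle of $F$, and let $(x_k)$ be the corresponding periodic solution of \eqref{eq:recurrence} for $t=0$. Define an operator $H$ on $\ell^\infty(\zz)$ by
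$$(Hv)_k=v_{k+1}-P_k'(x_k)v_k+b_kv_{k-1}.$$
The solutions of $Hv=0$ are the orbits of the tangent vectors $(v_1,v_0)$. Since the point is a saddle, none of them is bounded except 0, so $H$ is injective.

\medskip\noindent{\bf Step 1.} Periodic data.

\smallskip
By weak stability, the saddle continues holomorphically over the polydisk \eqref{eq:polydisk}. By Lemma \ref{lem:bounded}, all the functions $x_k(t)$ are bounded by $R$ there. For an $N$-periodic sequence $t$, let $X(t)$ be the derivative of $(x_k)_{k\in\zz}$ at the origin in the direction $t$. Differentiating \eqref{eq:recurrence} and using the Cauchy estimates, we get
\begin{equation}\label{eq:periodic}
HX(t)=t,\qquad \norm{X(t)}_\infty\leq\frac R\e\norm t_\infty .
\end{equation}

\medskip\noindent{\bf Step 2.} Arbitrary bounded data.

\smallskip
Let $L=\lfloor N/3\rfloor\geq N/4$. For $i\in\zz$, put
$$I_i=\zz\cap[iL,(i+1)L)\quad\text{and}\quad\theta_i(k)=\max\big(0,\,1-\dist(k,I_i)/L\big).$$
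Given $w\in\ell^\infty(\zz)$, let $t^i$ be the $N$-periodization of $w\mathbf 1_{I_i}$. The function $\theta_i$ is supported in $I_{i-1}\cup I_i\cup I_{i+1}$, which has at most $N$ elements. Hence $\theta_it^i=w\mathbf 1_{I_i}$. Define a linear operator $S$ by
$$Sw=\sum_{i\in\zz}\theta_iX(t^i).$$
By \eqref{eq:periodic}, $\norm S\leq3R/\e$. Moreover, for any sequences $\theta$ and $X$,
$$H(\theta X)_k-\theta(k)(HX)_k=\big(\theta(k+1)-\theta(k)\big)X_{k+1}+b_k\big(\theta(k-1)-\theta(k)\big)X_{k-1}.$$
For $\theta=\theta_i$, the right hand side vanishes outside $I_{i-1}\cup I_i\cup I_{i+1}$, and the increments of $\theta_i$ are at most $1/L$. Since $\e L\geq60M^2$, summing over $i$ gives
$$\norm{HS-\mathrm{id}}\leq\frac{3(1+M)R}{\e L}\leq\frac12 .$$
So $H$ has a right inverse of norm at most $C:=6R/\e$. As $H$ is injective, we conclude that
\begin{equation}\label{eq:inverse}
\norm v_\infty\leq C\norm{Hv}_\infty\quad\text{for all }v\in\ell^\infty(\zz).
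\end{equation}
The constant $C$ does not depend on the saddle.

\medskip\noindent{\bf Step 3.} Exponential estimates.

\smallskip
We use exponential weights, in the manner of Combes and Thomas \cite{ct}. Choose $\alpha>0$ such that $(1+M)(e^\alpha-1)\leq1/(2C)$. Let $\mu$ be the operator of multiplication by $e^{\alpha\min(\abs k,n)}$. Then $\norm{\mu H\mu^{-1}-H}\leq1/(2C)$, so \eqref{eq:inverse} yields $\norm{\mu s}_\infty\leq2C\norm{\mu Hs}_\infty$ for every bounded sequence $s$.

Let $v$ be the orbit of a vector $(v_1,v_0)$. If this vector is stable, put $s=v\mathbf 1_{\{k\geq1\}}$. If it is unstable, put $s=v\mathbf 1_{\{k\leq0\}}$. In both cases $s$ is bounded, and $Hs$ is supported on $\{0,1\}$, with values $\pm(v_1,-b_1v_0)$. Letting $n\to\infty$, we obtain
$$\abs{s_k}\leq2CMe^\alpha\,e^{-\alpha\abs k}\norm{(v_1,v_0)}\quad\text{for all }k\in\zz.$$

So $E^s$ is exponentially contracted in forward time, and $E^u$ in backward time, with the same constants for all saddles. Taking limits along saddles, we get two invariant families of lines with the same estimates along every orbit in $J^*$. They are distinct, because the second one is expanded in forward time. Thus $J^*$ is a hyperbolic set, and $F$ is hyperbolic by Theorem \ref{thm:known} (1). \qed

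\begin{proof}[Proof of Corollary \ref{coro:sinks}]
The tangencies given by Theorem \ref{theo:palis} are not persistent. So by Theorem \ref{thm:dl}, $\tau_n$ belongs to the bifurcation locus of the family $(f^n+\tau)_\tau$, and it is a limit of parameters with infinitely many sinks. For the second item, Theorem \ref{theo:long} shows that the open polydisk \eqref{eq:polydisk} meets the bifurcation locus, and we apply Theorem \ref{thm:dl} again.
\end{proof}

\subsection{A case where the iterates themselves bifurcate}
The hypothesis of our last result holds, for instance, at a point of $J^*$ where a stable manifold of a hyperbolic set is tangent to an unstable manifold of a hyperbolic set. One takes for $\omega$ a linear form that vanishes on the common tangent line. The two manifolds need not belong to periodic points.

\begin{prop}\label{prop:summable}
Assume that there are a point $z\in J^*$ and a non-zero linear form $\omega$ such that the forms $\omega_k=\omega\circ(Df^k_z)^{-1}$ satisfy $\sum_{k\in\zz}\norm{\omega_k}<\infty$. Then for every large $n$, the parameter $\tau=0$ belongs to the bifurcation locus of the family $(f^n+\tau)_\tau$.
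\end{prop}

\begin{proof}
Choose $e\in\cd$ with $\omega(e)=1$, and let $n$ be so large that $\sum_{\abs k\geq n}\abs{\omega_k(e)}<1$. Suppose that the family is weakly stable near 0. Then all saddles continue holomorphically over a fixed ball, and they stay uniformly bounded. Their derivatives in the direction $e$ form a bounded vector field $X$ on the set of saddles, which satisfies $X(f^n(q))=Df^n_qX(q)+e$.

Let $q$ tend to $z$. A diagonal extraction gives a bounded sequence $(X_m)_{m\in\zz}$ such that $X_{m+1}=Df^n_{f^{mn}(z)}X_m+e$. Therefore
$$\omega_{(m+1)n}(X_{m+1})-\omega_{mn}(X_m)=\omega_{(m+1)n}(e).$$
Summing over $m\in\zz$ gives $\sum_m\omega_{mn}(e)=0$, which contradicts the choice of $n$.
\end{proof}

\end{document}
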